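\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mean}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nondegenerate Wente tori and constant mean curvature tori in homogeneous three-manifolds}
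\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1986, Wente found immersed tori of constant mean curvature in Euclidean space. The construction carries over to the other space forms, but not to spaces such as $\mathbb{H}^2\times\R$, $\mathrm{Nil}_3$ or $\mathrm{Sol}_3$.

We prove that every homogeneous and every closed Riemannian three-manifold contains an immersed torus of constant mean curvature $H$, for each sufficiently large $H$.

These tori are perturbations of small Wente tori. The main step is to show that infinitely many Wente tori, including the one with threefold symmetry, have no Jacobi fields besides those of rigid motions. We linearize the planarity of their curvature lines and obtain a separable equation. One of its two parts is the Lam\'e equation on the critical rhombic lattice of Bobenko, Hoffmann and Sageman-Furnas.

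The same argument gives tori of constant anisotropic mean curvature for every surface energy close to the area.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Closed surfaces of constant mean curvature are the critical points of area under a volume constraint. Hopf proved that the only ones of genus zero in $\R^3$ are round spheres, and asked about higher genus~\cite{Hopf}. Wente answered with immersed tori~\cite{Wente}, which Abresch and Walter then expressed in elliptic functions~\cite{Abresch,Walter87}. All constant mean curvature tori in $\R^3$ were classified soon afterwards~\cite{PS,Bobenko}, and Kapouleas constructed surfaces of higher genus~\cite{Kapouleas91,Kapouleas95}. Wente tori also have counterparts in $\mathbb{S}^3$ and $\mathbb{H}^3$~\cite{Walter89,Bobenko,UY}.

We consider the corresponding problem in the remaining homogeneous geometries: does every homogeneous three-manifold contain an immersed torus of constant mean curvature?

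The case of genus zero is completely understood. Abresch and Rosenberg extended Hopf's theorem to the spaces with a four dimensional isometry group~\cite{AR04,AR05}, and Meeks, Mira, P\'erez and Ros classified the spheres in all homogeneous three-manifolds~\cite{MMPR}. See~\cite{FM} for a survey of the subject. Much less is known in genus one. There are tori in $\mathbb{S}^2\times\R$ and in the Berger spheres~\cite{PR,Torralbo,MT}. In a general manifold, Mazzeo and Pacard constructed tubes around a nondegenerate simple closed geodesic, for mean curvatures in a sequence of intervals~\cite{MP}. But $\mathbb{H}^2\times\R$, $\mathrm{Nil}_3$ and $\mathrm{Sol}_3$ have no closed geodesics, and to our knowledge no constant mean curvature torus was known in any of them.

We answer the question affirmatively. Theorem~\ref{thm:existence} shows that a Riemannian three-manifold with cocompact isometry group contains an immersed torus of constant mean curvature $H$ for every sufficiently large $H$. This covers all homogeneous manifolds, and all closed manifolds without any genericity assumption. The number of noncongruent tori tends to infinity with $H$.

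At small scales every metric is almost Euclidean, so it is natural to shrink a Wente torus and perturb it. Ye and Pacard--Xu did this with round spheres~\cite{Ye,PX}, and Ikoma, Malchiodi and Mondino did it with Willmore tori~\cite{IMM}. The method needs a \emph{nondegenerate} model, one whose Jacobi fields all come from rigid motions. This is the difficulty here. The spectrum of the Jacobi operator of Wente tori has been estimated and studied numerically~\cite{LSR,Rossman}, but we know of no earlier proof that any constant mean curvature torus in $\R^3$ is nondegenerate.

Our proof builds on an idea of Bobenko, Hoffmann and Sageman-Furnas~\cite{BHS}, which led them to compact Bonnet pairs~\cite{BHS-Bonnet}. On an isothermic surface with one family of planar curvature lines, the two period problems decouple. The planar lines are governed by a Lam\'e equation, and they close only for suitable data on a rhombic lattice, whatever the surface does in the other direction. That direction contributes just a rotation angle. All Wente tori belong to one critical rhombic lattice. We show that the same decoupling holds for the linearized problem, so that the Jacobi fields can be counted on this one lattice.

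In Section~\ref{sec:wente} we parametrize the Wente tori by a rotation angle $\Phi\in(0,\pi)\cap\pi\mathbb{Q}$ and determine the periodic spectrum of the critical Lam\'e operator. In Section~\ref{sec:jacobi} we attach to each Jacobi field the rate at which it destroys planarity. This function is a linearized form of Shiffman's field~\cite{Shiffman}. A closely related field was found by Hauswirth~\cite{Hauswirth} and used, together with separation of variables, for minimal annuli in $\mathbb{S}^2\times\R$~\cite{HKS}. In our setting it solves a sum of two Lam\'e equations with real poles. The result is Theorem~\ref{thm:nondegenerate}: every Wente torus with $\Phi\geq\pi/4$ is nondegenerate.

Section~\ref{sec:manifolds} contains the perturbation argument, which follows the variational scheme of~\cite{PX}. It applies equally to anisotropic surface energies. For these, the analogs of the theorems of Hopf and Alexandrov are known~\cite{KP,HLMG}. Theorem~\ref{thm:anisotropic} gives the analog of Wente's theorem for all energies close to the area.

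Our existence results are perturbative. We do not determine the full range of mean curvatures for which tori exist, and we do not decide whether all Wente tori with $\Phi<\pi/4$ are nondegenerate.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Structure equations and Jacobi fields}

Let $f(u,v)$ be an immersion into $\R^3$ with metric $e^{2\omega}(du^2+dv^2)$, whose coordinate lines are curvature lines with principal curvatures $e^{-\omega}\sinh\omega$ and $e^{-\omega}\cosh\omega$. Its mean curvature is $1/2$. The frame $e_1=e^{-\omega}f_u$, $e_2=e^{-\omega}f_v$, $n=e_1\times e_2$ satisfies
\begin{equation}
\label{eq:frame}
\begin{aligned}
(e_1)_u&=-\omega_v e_2+\sinh\omega\; n, & (e_2)_u&=\omega_v e_1, & n_u&=-\sinh\omega\; e_1,\\
(e_1)_v&=\omega_u e_2, & (e_2)_v&=-\omega_u e_1+\cosh\omega\; n, & n_v&=-\cosh\omega\; e_2.
\end{aligned}
\end{equation}
With $\Delta=\partial_u^2+\partial_v^2$, the integrability condition is the sinh-Gordon equation
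\begin{equation}
\label{eq:sinhGordon}
\Delta\omega+\sinh\omega\cosh\omega=0.
\end{equation}
Conversely, a solution on $\R^2$ determines such an immersion up to a rigid motion.

A normal variation $\varphi n$ changes twice the mean curvature at the rate $e^{-2\omega}(\Delta\varphi+\cosh(2\omega)\varphi)$. A \emph{Jacobi field} is a solution of
\begin{equation}
\label{eq:jacobi}
\Delta\varphi+\cosh(2\omega)\,\varphi=0.
\end{equation}
Note that this is also the linearization of \eqref{eq:sinhGordon}. Each Killing field $Y$ of $\R^3$ gives a \emph{trivial} Jacobi field $(Y\circ f)\cdot n$.

\begin{definition}
A constant mean curvature torus is \emph{nondegenerate} if all Jacobi fields on it are trivial.
\end{definition}

\subsection{Hill operators with complex potentials}
\label{sec:hill}

Let $V$ be a smooth complex valued function of period $T$. Denote by $M(\lambda)$ the monodromy matrix of $-y''+Vy=\lambda y$ over one period. Then $\det M=1$, and the \emph{discriminant} $D=\frac12\tr M$ is entire. We use two standard facts.
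\begin{enumerate}
\item[(H1)] The eigenvalues of $-\partial^2+V$ on functions of period $mT$ are the zeros of $2-\tr M(\lambda)^m$. The dimension of each generalized eigenspace is the order of the zero~\cite[Sec.~2]{Naimark}. For $m=2$ this function is $4(1-D^2)$.
\item[(H2)] We have $D(\lambda)=\cos(T\sqrt\lambda)+O\big(|\lambda|^{-1/2}e^{T|\Im\sqrt\lambda|}\big)$, see~\cite[Ch.~1]{PT}. By Rouch\'e's theorem, for large integers $m$ the function $1-D^2$ has exactly $2m+1$ zeros, counted with multiplicity, in the disk $|\lambda|<(m+\frac12)^2\pi^2/T^2$.
\end{enumerate}

\section{Wente tori and Lam\'e equations on rhombic lattices}
\label{sec:wente}

The first two subsections recall the description of Wente tori due to Abresch and Walter~\cite{Abresch,Walter87}. We include short proofs to fix the normalization. We then study the two Lam\'e operators attached to the two families of curvature lines.

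\subsection{Computing the metric}

Let $K$ and $E$ be the complete elliptic integrals of modulus $k$, and let $k'=\sqrt{1-k^2}$. The ratio $E/K$ is the mean value of $\dn^2$ and decreases from $1$ to $0$. Throughout, $k$ is the unique modulus with
\begin{equation}
\label{eq:critical}
K=2E, \qquad k^2\approx0.826.
\end{equation}
The identity $\dn(x)\dn(x+K)=k'$ gives $E/K\geq k'$, so $k^2\geq3/4$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:Kbound}
K=2E\leq\pi\sqrt{1-k^2/2}<\pi k.
\end{equation}

For a parameter $\alpha>0$ we set
\begin{equation*}
A=\alpha^2kk',\qquad a=\alpha^2(2k^2-1),\qquad b=-1-a.
\end{equation*}
Then $a>0$, $b<-1$ and $a^2+4A^2=\alpha^4$. Let $F(u)$ and $G(v)$ be the nonconstant real solutions of
\begin{equation}
\label{eq:FG}
F'^2=A(1-F^4)+aF^2,\qquad G'^2=A(1-G^4)+bG^2
\end{equation}
with a maximum at the origin. Explicitly, $F(u)=\sqrt{k/k'}\,\cn(\alpha u,k)$, and $G$ has the same form with another frequency and modulus. The zeros of $F$ are simple, at distance $T=2K/\alpha$ from each other, and $F(u+T)=-F(u)$. We write $\tilde T$ for the corresponding half period of $G$.

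The logarithmic derivatives $\rho=F'/F$ and $\sigma=G'/G$ have periods $T$ and $\tilde T$. From \eqref{eq:FG} we get
\begin{equation}
\label{eq:rho}
\begin{gathered}
\rho^2=A(F^{-2}-F^2)+a,\qquad \rho'=-A(F^{-2}+F^2),\qquad \rho^2+\rho'=a-2AF^2,\\
\rho'^2=(\rho^2-a)^2+4A^2,\qquad \rho''=2\rho(\rho^2-a).
\end{gathered}
\end{equation}
The same formulas hold for $\sigma,G,b$. Between consecutive poles, $\rho$ and $\sigma$ decrease from $+\infty$ to $-\infty$.

\begin{lemma}
\label{lem:metric}
The function $\omega=2\artanh(FG)$ is a real analytic solution of \eqref{eq:sinhGordon} on $\R^2$. The $u$-curves of the corresponding immersion $f$ are planar.
\end{lemma}
\begin{proof}
Let $x=\max F^2$ and $y=\max G^2$. Then $x-1/x=a/A$ and $y-1/y=b/A<-a/A$, so $xy<1$ and $\omega$ is well defined. We have
\begin{equation*}
\sinh\omega=\frac{2FG}{1-F^2G^2},\qquad \cosh\omega=\frac{1+F^2G^2}{1-F^2G^2},\qquad \omega_u=\rho\sinh\omega,\qquad \omega_v=\sigma\sinh\omega.
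\end{equation*}
Since $1+a+b=0$, the formulas \eqref{eq:rho} give
\begin{equation}
\label{eq:sums}
1+\rho^2+\sigma^2=A(F^2+G^2)\frac{1-F^2G^2}{F^2G^2},\qquad
\rho'+\sigma'=-A(F^2+G^2)\frac{1+F^2G^2}{F^2G^2}.
\end{equation}
Therefore
\begin{equation}
\label{eq:separatedGauss}
\rho'+\sigma'+(1+\rho^2+\sigma^2)\cosh\omega=0,
\end{equation}
which is \eqref{eq:sinhGordon} divided by $\sinh\omega$. By \eqref{eq:frame}, the nonzero vector $Ge_2+G'n$ does not depend on $u$. It is orthogonal to $f_u$, so the $u$-curves are planar.
\end{proof}

\subsection{Closing the surfaces into tori}

Define the angle
\begin{equation}
\label{eq:Phi}
\Phi=\alpha^2\int_0^{\tilde T}\frac{dv}{1+\sigma^2}
=\int_{-\infty}^{\infty}\frac{\alpha^2\,d\sigma}{(1+\sigma^2)\sqrt{(\sigma^2+1+a)^2+4A^2}}.
\end{equation}
The ratios $a/\alpha^2$ and $A/\alpha^2$ do not depend on $\alpha$. Hence the last integrand increases with $\alpha$ from $0$ to $1/(1+\sigma^2)$, and $\alpha\mapsto\Phi$ is an increasing bijection from $(0,\infty)$ to $(0,\pi)$. The square root exceeds $1+\sigma^2$, so
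\begin{equation}
\label{eq:PhiBound}
\Phi<\frac{\pi}{2}\,\alpha^2.
\end{equation}

\begin{proposition}
\label{prop:closing}
The immersion $f$ has period $2T$ in $u$. The shift $v\mapsto v+2\tilde T$ acts on it as a rotation about an axis by the angle $2\Phi$.
\end{proposition}
\begin{proof}
Both shifts preserve $\omega$, so they act as rigid motions.

Choose $v_0$ with $G(v_0)=0$. Along this line $\omega=0$ and $\omega_v=\pm2\alpha k\cn(\alpha u)$. By \eqref{eq:frame}, $f(\cdot,v_0)$ is a plane curve of unit speed with tangent angle $\mp2\arcsin(k\sn(\alpha u))$. Its tangent has the components $2\dn^2-1$ and $\mp2k\sn\dn$, and by \eqref{eq:critical} both have mean zero. So the curve and the frame close after $2T$, and the first motion is the identity.

Along $u=0$ we have $\omega_u=0$. Hence $e_1$ is constant, the curve $f(0,\cdot)$ lies in a plane orthogonal to it, and the pair $e_2,n$ turns with angular speed $\cosh\omega$. Since $\rho(0)=0$ and $\rho'(0)=-\alpha^2$, equation \eqref{eq:separatedGauss} gives
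\begin{equation*}
\int_0^{\tilde T}\cosh\omega(0,v)\,dv=\int_0^{\tilde T}\frac{\alpha^2-\sigma'}{1+\sigma^2}\,dv=\Phi+\pi.
\end{equation*}
Thus the second motion preserves this plane and turns it by $2\Phi+2\pi$. As $0<2\Phi<2\pi$, it is a rotation about an axis.
\end{proof}

\begin{definition}
Let $\Phi/\pi\in(0,1)$ be rational with denominator $N$. Then $f$ has the periods $2T$ in $u$ and $2N\tilde T$ in $v$. The induced immersion of the quotient $\T$ of $\R^2$ by the full period lattice of $f$ is the \emph{Wente torus with angle $\Phi$}.
\end{definition}

The angle $\Phi=\pi/3$ gives the familiar torus with threefold symmetry.

\subsection{Floquet multipliers of the Lam\'e equations}

Consider the operators
\begin{equation}
\label{eq:lame}
L=-\partial_u^2+2\rho^2-2a,\qquad \tilde L=-\partial_v^2+2\sigma^2-2b.
\end{equation}
Their potentials have real poles, so we let them act on the lines $\Im u=\delta$ and $\Im v=\delta$. Here $\delta>0$ is so small that $F,F',G,G'$ have no zeros or poles with imaginary part in $(0,\delta]$, and that $1\pm\ci G^2$ and $1-F^2G^2$ do not vanish for imaginary parts in $[0,\delta]$. We are free to decrease $\delta$ later. On these lines $L$ and $\tilde L$ are Hill operators as in Section~\ref{sec:hill}, with periods $T,\tilde T$ and discriminants $D,\tilde D$.

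We write $\mean{\cdot}$ for the mean value of a periodic function along such a line. The means $\mu=\mean{F^2}$ and $\tilde\mu=\mean{G^2}$ can be computed on the real axis and are positive. Since $\mean{\rho'}=\mean{\sigma'}=0$, the formulas \eqref{eq:rho} give
\begin{equation}
\label{eq:inverseMeans}
\mean{F^{-2}}=-\mu,\qquad \mean{G^{-2}}=-\tilde\mu.
\end{equation}
Also, $a-2AF^2=\alpha^2(1-2\dn^2(\alpha u))$, so \eqref{eq:critical} implies
\begin{equation}
\label{eq:means}
c:=\mean{\rho^2}=a-2A\mu=0,\qquad \tilde c:=\mean{\sigma^2}=b-2A\tilde\mu<-1.
\end{equation}

\begin{remark}
Up to a shift and an additive constant, $\rho^2$ is a Weierstrass $\wp$ function on a rhombic lattice. So $L$ is a Lam\'e operator. In Weierstrass notation the equation $c=0$ reads $\eta_1+\omega_1e_1=0$. It singles out the lattice with $\tau_0\approx\frac12+0.3547\,\ci$, which is the critical lattice in~\cite[Sec.~5.1]{BHS}. The parameter $\alpha$ only rescales $L$.
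\end{remark}

The next lemma is Hermite's solution of the Lam\'e equation, written in real form.

\begin{lemma}
\label{lem:floquet}
Let $P(\lambda)=\lambda\big((\lambda+a)^2+4A^2\big)$. For $\lambda>0$ the equation $Ly=\lambda y$ has two independent solutions with multipliers $e^{\pm\ci\theta(\lambda)}$ over the period $T$, where
\begin{equation}
\label{eq:theta}
\theta(\lambda)=\pi+\sqrt{P(\lambda)}\int_0^T\frac{du}{\rho^2+\lambda}.
\end{equation}
This function satisfies
\begin{equation}
\label{eq:thetaProperties}
\theta(0+)=2\pi,\qquad \theta'(\lambda)=\frac{T(\lambda+c)}{2\sqrt{P(\lambda)}},\qquad \theta(\lambda)=T\sqrt\lambda+o(1)\quad(\lambda\to\infty).
\end{equation}
For all real $\lambda$ we have
\begin{equation}
\label{eq:discriminant}
D(\lambda)=\cos\big(\sqrt\lambda\,h(\lambda)\big),\qquad h(\lambda)=\int_0^1\frac{T(\lambda t^2+c)\,dt}{\sqrt{(\lambda t^2+a)^2+4A^2}}.
\end{equation}
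The same holds for $\tilde L$, with $b,\tilde T,\tilde c$ in place of $a,T,c$. We mark the resulting functions by a tilde.
\end{lemma}
\begin{proof}
We use only \eqref{eq:rho}, so the proof applies to both operators. Put $x=\rho^2$, $R=x+\lambda$ and $Q(x)=x((x-a)^2+4A^2)$. Then $R_u^2=4Q(x)$ and $R_{uu}=2Q'(x)$. Moreover $P(\lambda)=-Q(x-R)$, and Taylor expansion at $x$ gives
\begin{equation}
\label{eq:taylor}
RQ'(x)-Q(x)-P=R^2(2x-2a-\lambda),\qquad RP'-2P=R^3-RQ'(x)+2Q(x).
\end{equation}
The functions
\begin{equation*}
y=\frac{\sqrt{F'^2+\lambda F^2}}{F}\,\exp\Big(\pm\ci\sqrt P\int\frac{du}{R}\Big)
\end{equation*}
are meromorphic near the real axis, and the first factor is a square root of $R$. Hence
\begin{equation*}
\frac{y''}{y}=\frac{\frac12RR_{uu}-\frac14R_u^2-P}{R^2}=2\rho^2-2a-\lambda
\end{equation*}
by the first identity in \eqref{eq:taylor}. The first factor changes sign over a period, which gives \eqref{eq:theta}. The solutions continue to the line $\Im u=\delta$ with the same multipliers.

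The second identity in \eqref{eq:taylor} says that
\begin{equation*}
2\sqrt P\,\frac{\partial}{\partial\lambda}\frac{\sqrt P}{R}=R-\Big(\frac{R_u}{2R}\Big)_u
=\lambda+a-2AF^2-\Big(\frac{\rho\,(\lambda+a-2AF^2)}{R}\Big)_u.
\end{equation*}
The last bracket is smooth and $T$-periodic on the real axis. Integrating over a period yields the formula for $\theta'$.

For the two limits we substitute $du=d\rho/|\rho'|$, with $|\rho'|=\sqrt{(\rho^2-a)^2+4A^2}$. The kernel $\sqrt\lambda/(\rho^2+\lambda)$ has mass $\pi$. As $\lambda\to0$ it concentrates at $\rho=0$, and $\sqrt{P/\lambda}$ tends to the value of $|\rho'|$ there. So $\theta(0+)=2\pi$. As $\lambda\to\infty$ its mass escapes to infinity, where $\rho^2/|\rho'|\to1$. Therefore
\begin{equation*}
\lambda\int_0^T\frac{du}{R}=T-\int_0^T\frac{\rho^2\,du}{R}=T-\frac{\pi+o(1)}{\sqrt\lambda},
\end{equation*}
and $\theta=T\sqrt\lambda+o(1)$.

Finally, integrating $\theta'$ gives $\theta=2\pi+\sqrt\lambda\,h(\lambda)$. This proves \eqref{eq:discriminant} for $\lambda>0$. Both sides are real analytic on $\R$, so it holds for all real $\lambda$.
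\end{proof}

There are also elementary solutions at the two nonreal zeros of $P$. From $F''=aF-2AF^3$ and $(1/F)''=a/F+2A/F^3$ we find
\begin{equation}
\label{eq:edges}
\begin{aligned}
Ly_\pm&=(-a\pm2\ci A)\,y_\pm, & y_\pm&=F^{-1}\pm\ci F,\\
\tilde Lz_\pm&=(-b\pm2\ci A)\,z_\pm, & z_\pm&=G^{-1}\pm\ci G.
\end{aligned}
\end{equation}
These functions change sign under a shift by $T$ and $\tilde T$, respectively.

\subsection{Periodic spectrum on the critical lattice}

The spectrum of the Lam\'e operator on the critical rhombic lattice is studied in~\cite{HHV}. We need the periodic eigenvalues together with their multiplicities.

\begin{proposition}
\label{prop:spectrumL}
The eigenvalues of $L$ on functions of period $2T$ are the following.
\begin{enumerate}
\item The eigenvalue $0$. Its eigenfunctions have period $T$.
\item The eigenvalues $-a\pm2\ci A$. Their generalized eigenspaces are spanned by $y_\pm$.
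\item Real eigenvalues $\lambda_3<\lambda_4<\cdots$, defined by $\theta(\lambda_j)=j\pi$. They satisfy $\lambda_3>2\alpha^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $c=0$, the function $\theta$ increases from $2\pi$ to $\infty$, and $h$ has a simple zero at $\lambda=0$. By \eqref{eq:discriminant}, $D(0)=1$ and $1-D^2$ has a zero of order three at $0$. Each $\lambda_j$ is a double zero of $1-D^2=\sin^2\theta$. By \eqref{eq:edges}, the points $-a\pm2\ci A$ are zeros as well.

For large $m$, the asymptotics of $\theta$ place $\lambda_3,\dots,\lambda_m$ inside the disk in (H2). We have then found $3+2(m-2)+2=2m+1$ zeros in this disk. So there are no others, and the two nonreal zeros are simple. Now (H1) gives the list. The monodromy at $\lambda=0$ is unipotent, so a solution of period $2T$ has period $T$.

For the estimate, note that
\begin{equation*}
\theta'(\lambda)=\frac{T}{2\sqrt{\lambda+2a+\alpha^4/\lambda}}\leq\frac{T}{2\sqrt{2a+2\alpha^2}}=\frac{K}{2k\alpha^2}.
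\end{equation*}
As $\theta(\lambda_3)-\theta(0+)=\pi$, we obtain $\lambda_3\geq2\pi k\alpha^2/K$. This exceeds $2\alpha^2$ by \eqref{eq:Kbound}.
\end{proof}

\begin{proposition}
\label{prop:spectrumLtilde}
Let $\Phi/\pi$ be rational with denominator $N$. On functions of period $2N\tilde T$ the operator $\tilde L$ has the following properties.
\begin{enumerate}
\item It has no negative eigenvalues.
\item The generalized eigenspace of the eigenvalue $1$ has dimension two and consists of eigenfunctions.
\item The eigenspaces of $-b\pm2\ci A$ are spanned by $z_\pm$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\lambda<0$ we have $\tilde h(\lambda)<0$, because $\tilde c<0$. So $\tilde D(\lambda)>1$ by \eqref{eq:discriminant}, and no solution is periodic.

Next, $\tilde P(1)=a^2+4A^2=\alpha^4$. Comparing \eqref{eq:theta} with \eqref{eq:Phi} gives $\tilde\theta(1)=\pi+\Phi$. Hence both solutions from Lemma~\ref{lem:floquet} have period $2N\tilde T$. Moreover $\tilde\theta'(1)\neq0$, since $1+\tilde c<0$. Thus $2-2\cos(2N\tilde\theta)$ vanishes to order exactly two at $\lambda=1$, and the second claim follows from (H1).

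At $\lambda=-b\pm2\ci A$ a second solution is $z_\pm\int z_\pm^{-2}\,dv$. The function $z_\pm^{-2}=G^2/(1\pm\ci G^2)^2$ is regular on the real axis, where its imaginary part is $\mp2G^4/(1+G^4)^2$. So its mean is not zero, and the second solution is not periodic.
\end{proof}

\section{Jacobi fields on Wente tori}
\label{sec:jacobi}

Fix a Wente torus, and let $N$ be the denominator of $\Phi/\pi$. In this section Jacobi fields are complex valued solutions of \eqref{eq:jacobi} with periods $2T$ in $u$ and $2N\tilde T$ in $v$. They include all Jacobi fields on $\T$.

By ellipticity, they form a finite dimensional space of real analytic functions. After decreasing $\delta$, they all extend holomorphically to a neighborhood of $\{0\leq\Im u,\Im v\leq\delta\}$. In particular they restrict to the shifted torus
\begin{equation*}
\T_\delta=\big((\R+\ci\delta)/2T\Z\big)\times\big((\R+\ci\delta)/2N\tilde T\Z\big),
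\end{equation*}
and they are determined by this restriction. On $\T_\delta$ the functions $\sinh\omega$, $\rho$, $\sigma$ have neither zeros nor poles.

\subsection{The first variation of planarity}

The $u$-curves of a surface as in Section~\ref{sec:prelim} are planar when $\omega_v/\sinh\omega$ does not depend on $u$. This suggests attaching to a Jacobi field $\varphi$ the functions
\begin{equation}
\label{eq:chiS}
\chi=\frac{\varphi}{\sinh\omega},\qquad S=\chi_{uv}\,\sinh\omega.
\end{equation}
We call $S$ the \emph{planarity defect} of $\varphi$.

\begin{lemma}
\label{lem:shiffman}
On $\T_\delta$ we have
\begin{gather}
\label{eq:chi}
\Delta\chi+2\cosh\omega\,(\rho\chi_u+\sigma\chi_v)+\sinh^2\omega\,(1+\rho^2+\sigma^2)\,\chi=0,\\
\label{eq:separable}
(L+\tilde L)S=S.
\end{gather}
\end{lemma}
\begin{proof}
By linearity and analytic continuation it suffices to treat real $\varphi$, at real points where $\omega\neq0$. For the moment let $\omega$ be any smooth function without zeros. Put $\mathrm{s}=\sinh\omega$, $\mathrm{c}=\cosh\omega$ and
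\begin{equation*}
\psi=\log|\tanh(\omega/2)|,\qquad W=1+|\nabla\psi|^2,\qquad X=\psi_{uv},\qquad \mathcal{G}=\Delta\psi+\mathrm{c}W.
\end{equation*}
Then $d\omega=\mathrm{s}\,d\psi$, $d\mathrm{s}=\mathrm{s}\mathrm{c}\,d\psi$ and $d\mathrm{c}=\mathrm{s}^2d\psi$. The left hand side of \eqref{eq:sinhGordon} equals $\mathrm{s}\,\mathcal{G}$. Differentiating, and replacing $\Delta\psi$ by $\mathcal{G}-\mathrm{c}W$, we get
\begin{align*}
\mathcal{G}_{uv}&=\Delta X+2\mathrm{c}\,\nabla\psi\cdot\nabla X+(3\mathrm{s}^2W-2\mathrm{s}^2-2\mathrm{c}^2W)X+2(\mathrm{s}^2\psi_u\psi_v+\mathrm{c}X)\,\mathcal{G},\\
\Delta\mathrm{s}&=\mathrm{s}\,(\mathrm{s}^2W-\mathrm{s}^2-\mathrm{c}^2)+\mathrm{s}\mathrm{c}\,\mathcal{G}.
\end{align*}
With $\mathrm{c}^2-\mathrm{s}^2=1$ these combine to
\begin{equation}
\label{eq:shiffmanIdentity}
\Delta(\mathrm{s}X)-(2W-1)\,\mathrm{s}X=\mathrm{s}\,\big(\mathcal{G}_{uv}-(2\mathrm{s}^2\psi_u\psi_v+\mathrm{c}X)\,\mathcal{G}\big).
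\end{equation}

Now apply this to $\omega+\epsilon\varphi$, where $\omega$ is the Wente solution. At $\epsilon=0$ we have $\nabla\psi=(\rho,\sigma)$ and $X=0$. The first variations of $\psi$ and $\mathrm{s}X$ are $\chi$ and $S$. Since \eqref{eq:jacobi} is the linearization of \eqref{eq:sinhGordon}, we have $\mathcal{G}=O(\epsilon^2)$. The vanishing of the first variation of $\mathcal{G}$ is \eqref{eq:chi}. The first variation of \eqref{eq:shiffmanIdentity} is $\Delta S=(1+2\rho^2+2\sigma^2)S$. This is \eqref{eq:separable}, because $a+b=-1$.
\end{proof}

\subsection{Separation of variables}

Let $\cK$ be the space of smooth solutions of \eqref{eq:separable} on $\T_\delta$.

\begin{proposition}
\label{prop:kernel}
If $\Phi\geq\pi/4$, then
\begin{equation*}
\cK=\cK_0\oplus\C\,y_+z_-\oplus\C\,y_-z_+,
\end{equation*}
where $\dim\cK_0\leq4$ and the elements of $\cK_0$ have period $T$ in $u$.
\end{proposition}
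\begin{proof}
The space $\cK$ is finite dimensional by ellipticity. The operator $L$ commutes with $L+\tilde L$, so it acts on $\cK$ and splits it into generalized eigenspaces $\cK_\lambda$. On $\cK$ we have
\begin{equation}
\label{eq:opposite}
(L-\lambda)S=-\big(\tilde L-(1-\lambda)\big)S.
\end{equation}
Let $0\neq S\in\cK_\lambda$. As a function of $u$ it lies in the generalized eigenspace of $L$ for $\lambda$. By \eqref{eq:opposite}, as a function of $v$ it lies in the generalized eigenspace of $\tilde L$ for $1-\lambda$. If one of these two spaces consists of eigenfunctions, then both sides of \eqref{eq:opposite} vanish, and
\begin{equation}
\label{eq:tensor}
S\in\ker(L-\lambda)\otimes\ker\big(\tilde L-(1-\lambda)\big).
\end{equation}

We go through the list in Proposition~\ref{prop:spectrumL}, using Proposition~\ref{prop:spectrumLtilde} for $\tilde L$. By \eqref{eq:PhiBound} we have $\alpha^2>1/2$, so $\lambda_j>1$ for all $j\geq3$. Then $1-\lambda_j$ is negative and is not an eigenvalue of $\tilde L$. Hence these values do not occur.

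For $\lambda=0$ the generalized eigenspace of $\tilde L$ consists of eigenfunctions, so \eqref{eq:tensor} holds. Both factors have dimension at most two, and the first consists of functions of period $T$.

For $\lambda=-a\pm2\ci A$ the generalized eigenspace of $L$ is $\C\,y_\pm$, so \eqref{eq:tensor} holds again. Here $1-\lambda=-b\mp2\ci A$, and therefore $\cK_\lambda=\C\,y_\pm z_\mp$.
\end{proof}

The two solutions $y_\pm z_\mp$ do not come from periodic Jacobi fields.

\begin{lemma}
\label{lem:image}
If $\Phi\geq\pi/4$, then the planarity defect of every Jacobi field lies in $\cK_0$.
\end{lemma}
\begin{proof}
The shift $u\mapsto u+T$ changes the sign of $\omega$. So it preserves \eqref{eq:jacobi} and commutes with the map $\varphi\mapsto S$. We may therefore assume that $\varphi$ is either periodic or antiperiodic under this shift. In the first case $S\in\cK_0$, because $y_\pm$ are antiperiodic. In the second case
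\begin{equation*}
S=c_+y_+z_-+c_-y_-z_+
\end{equation*}
with constants $c_\pm$, and we show that they vanish.

The function $2\chi_{uv}=S\,\big((FG)^{-1}-FG\big)$ has mean zero in $u$ and in $v$ separately. By \eqref{eq:inverseMeans},
\begin{align*}
\mean{y_\pm F^{-1}}G^{-1}-\mean{y_\pm F}G&=(-\mu\pm\ci)\,G^{-1}-(1\pm\ci\mu)\,G=\pm\ci(1\pm\ci\mu)\,z_\pm,\\
\mean{z_\pm G^{-1}}F^{-1}-\mean{z_\pm G}F&=(-\tilde\mu\pm\ci)\,F^{-1}-(1\pm\ci\tilde\mu)\,F=\pm\ci(1\pm\ci\tilde\mu)\,y_\pm.
\end{align*}
So the two means are multiples of $z_+z_-$ and $y_+y_-$, and they vanish exactly when
\begin{equation*}
(1+\ci\mu)\,c_+=(1-\ci\mu)\,c_-,\qquad (1-\ci\tilde\mu)\,c_+=(1+\ci\tilde\mu)\,c_-.
\end{equation*}
Up to sign, the determinant of this system is $2\ci(\mu+\tilde\mu)\neq0$. Hence $c_+=c_-=0$.
\end{proof}

\subsection{Jacobi fields that preserve planarity}

\begin{lemma}
\label{lem:planarFields}
A Jacobi field with $S=0$ is a linear combination of $\omega_u$ and $\omega_v$.
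\end{lemma}
\begin{proof}
We have $\chi_{uv}=0$ on $\T_\delta$, so $\chi=\xi(u)+\eta(v)$ with periodic functions $\xi$ and $\eta$. Multiply \eqref{eq:chi} by $1-F^2G^2$ and use \eqref{eq:sums}. The result is
\begin{equation}
\label{eq:XY}
X_1(u)+G^2X_2(u)+Y_1(v)+F^2Y_2(v)=0,
\end{equation}
where
\begin{equation*}
X_1=\xi''+2\rho\xi'+4AF^2\xi,\qquad X_2=F^2(2\rho\xi'-\xi'')+4A\xi,
\end{equation*}
and $Y_1,Y_2$ are formed in the same way from $\eta,\sigma,G$.

Evaluating \eqref{eq:XY} at two points $v$ with different values of $G^2$ shows that $X_1=x_1+x_2F^2$ and $X_2=x_3+x_4F^2$ for some constants $x_i$. Then $Y_1=-x_1-x_3G^2$ and $Y_2=-x_2-x_4G^2$. Moving a constant $t$ from $\eta$ to $\xi$ adds $4At$ to both $x_2$ and $x_3$. So we may assume that $x_2=-x_3$.

By \eqref{eq:rho} we have $F^2X_1+X_2=4F^2(\rho\xi'-\rho'\xi)$, and likewise in $v$. Thus
\begin{align*}
4(\rho\xi'-\rho'\xi)&=x_3(F^{-2}-F^2)+(x_1+x_4),\\
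4(\sigma\eta'-\sigma'\eta)&=x_3(G^{-2}-G^2)-(x_1+x_4).
\end{align*}
Put $p=x_3/(4A)$ and $q=(x_1+x_4)/4-pa$. Using \eqref{eq:rho} and $a+b=-1$, these equations become
\begin{equation}
\label{eq:quotients}
\Big(\frac\xi\rho\Big)'=p+\frac{q}{\rho^2},\qquad \Big(\frac\eta\sigma\Big)'=p+\frac{p-q}{\sigma^2}.
\end{equation}

Both left hand sides have mean zero. From \eqref{eq:rho} we also get $(\rho'/\rho)'=\rho^2-(a^2+4A^2)\rho^{-2}$, and likewise for $\sigma$. So by \eqref{eq:means},
\begin{equation*}
\mean{\rho^{-2}}=\frac{c}{a^2+4A^2}=0,\qquad \mean{\sigma^{-2}}=\frac{\tilde c}{b^2+4A^2}\neq0.
\end{equation*}
The first equation in \eqref{eq:quotients} now gives $p=0$, and the second gives $q=0$. Hence $\xi$ and $\eta$ are constant multiples of $\rho$ and $\sigma$. Multiplying by $\sinh\omega$ proves the claim.
\end{proof}

\subsection{Counting the Jacobi fields}

\begin{theorem}
\label{thm:nondegenerate}
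Every Wente torus with angle $\Phi\geq\pi/4$ is nondegenerate. The map $Y\mapsto(Y\circ f)\cdot n$ is an isomorphism from the six dimensional space of Killing fields of $\R^3$ onto the space of its real Jacobi fields.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:image} and Proposition~\ref{prop:kernel}, the linear map $\varphi\mapsto S$ has rank at most four. By Lemma~\ref{lem:planarFields} its kernel has dimension at most two. So the space of Jacobi fields has dimension at most six.

It remains to see that the map in the statement is injective. If $(Y\circ f)\cdot n=0$, then $Y\circ f=df(V)$ for a vector field $V$ on $\T$ whose flow preserves both fundamental forms. This flow preserves the Hopf differential, which is a nonzero constant multiple of $(du+\ci\,dv)^2$. So $V$ has constant coefficients, and the derivative of $\omega$ along $V$ vanishes. Since $\rho(u)$ and $\sigma(v)$ are linearly independent, $V=0$. Then $Y$ vanishes on a surface, so $Y=0$.
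\end{proof}

\begin{remark}
The bound on $\Phi$ was used only to ensure that $\lambda_3>1$. For smaller angles, a nontrivial Jacobi field can exist only if $1-\lambda_j$ is a periodic eigenvalue of $\tilde L$ for one of the finitely many $\lambda_j\leq1$. We do not know whether this ever happens.
\end{remark}

\section{Constant mean curvature tori in Riemannian three-manifolds}
\label{sec:manifolds}

From now on $f:\T\to\R^3$ is a Wente torus with $\Phi\geq\pi/4$, and all functions are real valued. We perturb $f$ by a Lyapunov--Schmidt reduction, as Pacard and Xu did for spheres~\cite{PX}. The six remaining equations are solved by maximizing over all positions of the torus.

\subsection{Reduction to a finite dimensional problem}

Let $B\subset\R^3$ be a closed ball centered at the origin, so large that $f(\T)$ lies in the interior of $\frac12B$. An \emph{integrand} is a function $\Psi(x,\zeta)$ on $B\times(\R^3\setminus\{0\})$ that is positively homogeneous of degree one in $\zeta$. We denote by $\|\Psi\|$ its $C^5$ norm on $B\times\{1\leq|\zeta|\leq2\}$. It defines the functional
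\begin{equation*}
\cE_\Psi(X)=\int_\T\Psi(X,X_u\times X_v)\,du\,dv
\end{equation*}
on immersions $X:\T\to B$, which is invariant under orientation preserving reparametrizations. The torus $f$ is a critical point for
\begin{equation*}
\Psi_0(x,\zeta)=|\zeta|+\tfrac13\,x\cdot\zeta,
\end{equation*}
that is, for the sum of area and signed volume.

Let $dA$ be the area element of $f$. Let $\cN$ be the space of its Jacobi fields and $\cN^\perp$ the orthogonal complement in $L^2(dA)$. For $\varphi$ small in $C^{2,1/2}(\T)$, define the Euler--Lagrange operator $\cM_\Psi(\varphi)$ by
\begin{equation*}
\frac{d}{dt}\Big|_{t=0}\cE_\Psi\big(f+(\varphi+t\psi)n\big)=\int_\T\cM_\Psi(\varphi)\,\psi\,dA\qquad\text{for all }\psi.
\end{equation*}
The map $(\Psi,\varphi)\mapsto\cM_\Psi(\varphi)\in C^{0,1/2}(\T)$ is continuously differentiable and vanishes at $(\Psi_0,0)$. Its derivative in $\varphi$ at that point is $-e^{-2\omega}(\Delta+\cosh2\omega)$. This operator is elliptic and self-adjoint with kernel $\cN$, so it maps $C^{2,1/2}\cap\cN^\perp$ isomorphically onto $C^{0,1/2}\cap\cN^\perp$.

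By the implicit function theorem, for $\Psi$ near $\Psi_0$ there is a unique small $\varphi_\Psi\in\cN^\perp$ with
\begin{equation}
\label{eq:reduction}
\kappa_\Psi:=\cM_\Psi(\varphi_\Psi)\in\cN.
\end{equation}
It is a $C^1$ function of $\Psi$, and $\|\varphi_\Psi\|_{C^{2,1/2}}\leq C\|\Psi-\Psi_0\|$. If $\Psi$ is smooth, so is $\varphi_\Psi$ by elliptic regularity. We write
\begin{equation*}
X_\Psi=f+\varphi_\Psi n,\qquad \cR(\Psi)=\cE_\Psi(X_\Psi).
\end{equation*}
For a Killing field $Y$ of $\R^3$ we put $|Y|=\max_B|Y(x)|$.

\begin{lemma}
\label{lem:criterion}
There is $\epsilon_0>0$ with the following property. Let $\Psi$ be a smooth integrand with $\|\Psi-\Psi_0\|<\epsilon_0$. Suppose that for every Killing field $Y$ there are a smooth family of integrands $\Psi^t$ and a smooth family of embeddings $\Theta^t:\frac12B\to B$, equal to $\Psi$ and the inclusion at $t=0$, such that:
\begin{enumerate}
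\item $\cE_{\Psi^t}(X)=\cE_\Psi(\Theta^t\circ X)$ for all immersions $X:\T\to\frac12B$;
\item the field $\hat Y=\partial_t\Theta^t|_{t=0}$ satisfies $|\hat Y(x)-Y(x)|\leq\epsilon_0|Y|$ on $\frac12B$;
\item the derivative of $\cR(\Psi^t)$ vanishes at $t=0$.
\end{enumerate}
Then $X_\Psi$ is a critical point of $\cE_\Psi$.
\end{lemma}
\begin{proof}
Write $X=X_\Psi$ and $\kappa=\kappa_\Psi$, and let $\nu$ be the Euclidean unit normal of $X$. Every variation field $V$ along $X$ is the sum of a tangential field and $\frac{V\cdot\nu}{n\cdot\nu}\,n$. Tangential fields do not change $\cE_\Psi$ to first order. So the first variation in the direction $V$ is $\int\kappa\,\frac{V\cdot\nu}{n\cdot\nu}\,dA$, and we have to show that $\kappa=0$.

By Theorem~\ref{thm:nondegenerate} there is a Killing field $Y$ with $(Y\circ f)\cdot n=\kappa$ and $|Y|\leq C\|\kappa\|_{L^2}$. Take the families belonging to this $Y$, and let $\dot\varphi$ be the derivative of $\varphi_{\Psi^t}$ at $t=0$. The first and third assumptions give
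\begin{equation*}
0=\int_\T\kappa\,\frac{(\hat Y\circ X)\cdot\nu}{n\cdot\nu}\,dA+\int_\T\kappa\,\dot\varphi\,dA.
\end{equation*}
The last integral vanishes, since $\dot\varphi\in\cN^\perp$. By the second assumption and the bound on $\varphi_\Psi$, the quotient in the first integral differs from $\kappa$ by at most $C\epsilon_0|Y|$. Hence $0\geq(1-C\epsilon_0)\|\kappa\|_{L^2}^2$, with $C$ depending only on $f$ and $B$. For small $\epsilon_0$ this forces $\kappa=0$.
\end{proof}

\subsection{Tori in homogeneous and in closed three-manifolds}

A group of isometries of $M$ is \emph{cocompact} if the translates of some compact set cover $M$.

\begin{theorem}
\label{thm:existence}
Let $(M,g)$ be a smooth Riemannian three-manifold without boundary whose isometry group is cocompact. Let $f$ be a Wente torus with angle $\Phi\geq\pi/4$. Then there are constants $H_0$ and $C$ such that for every $H\geq H_0$ the manifold $M$ contains an immersed torus of constant mean curvature $H$. It has the form
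\begin{equation*}
\exp_p\Big(\frac{1}{2H}\,e\,(f+\varphi n)\Big),\qquad \|\varphi\|_{C^{2,1/2}}\leq CH^{-2},
\end{equation*}
for a point $p\in M$, a linear isometry $e:\R^3\to T_pM$ and a smooth function $\varphi$.
\end{theorem}
\begin{proof}
Put $r=1/(2H)$. For each orthonormal frame $z=(p,e)$ of $M$ consider
\begin{equation*}
\iota_z:B\to M,\quad \iota_z(x)=\exp_p(r\,e(x)),\qquad g_z=r^{-2}\iota_z^*g.
\end{equation*}
By cocompactness the following holds for small $r$, uniformly in $z$. The map $\iota_z$ is an embedding, and $g_z$ differs from the Euclidean metric by $O(r^2)$ in every $C^m$ norm. Define
\begin{equation*}
\Psi_z(x,\zeta)=\sqrt{\det g_z(x)}\,\sqrt{g_z^{ij}(x)\zeta_i\zeta_j}+(x\cdot\zeta)\int_0^1t^2\sqrt{\det g_z(tx)}\,dt.
\end{equation*}
The first term gives the area with respect to $g_z$. The second gives the integral of a primitive of the volume form of $g_z$. So the critical points of $\cE_{\Psi_z}$ have mean curvature $1/2$ in $g_z$, and their images under $\iota_z$ have mean curvature $H$ in $g$. Moreover $\|\Psi_z-\Psi_0\|=O(r^2)$.

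The function $z\mapsto\cR(\Psi_z)$ on the orthonormal frame bundle is $C^1$. It is invariant under the isometries of $M$, since $g_z$ is. By cocompactness it attains a maximum at some $z=(p,e)$. We check the assumptions of Lemma~\ref{lem:criterion} for $\Psi=\Psi_z$.

Let $Y(x)=w+\Omega x$ with $\Omega$ skew symmetric. Let $z(t)$ be the frame obtained by parallel transport of $e\circ\exp(t\Omega)$ along the geodesic from $p$ to $\iota_z(tw)$. For small $t$ set
\begin{equation*}
\Psi^t=\Psi_{z(t)},\qquad \Theta^t=\iota_z^{-1}\circ\iota_{z(t)}.
\end{equation*}
The map $\Theta^t$ is an orientation preserving isometry from $g_{z(t)}$ to $g_z$. Two primitives of a volume form on a ball differ by an exact form, so they have the same integral over a closed surface. This gives the first assumption.

In the chart $\iota_z$, the map $\Theta^t$ is built from the exponential map and the parallel transport of $g_z$. For the Euclidean metric the same construction gives $x\mapsto tw+\exp(t\Omega)x$. Hence $\hat Y=Y+O(r^2)|Y|$, which is the second assumption for small $r$. The third holds because $z$ is a maximum.

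So $X_{\Psi_z}$ is a critical point of $\cE_{\Psi_z}$, and $\iota_z\circ X_{\Psi_z}$ is the required torus.
\end{proof}

\begin{corollary}
Every homogeneous and every closed Riemannian three-manifold contains immersed tori of constant mean curvature $H$ for all sufficiently large $H$. In particular this holds for $\mathbb{H}^2\times\R$, $\mathrm{Nil}_3$, $\mathrm{Sol}_3$ and $\widetilde{\mathrm{SL}}_2(\R)$. The number of pairwise noncongruent such tori tends to infinity with $H$.
\end{corollary}
\begin{proof}
In both cases the isometry group is cocompact. For the last claim, apply Theorem~\ref{thm:existence} to any finite set of angles in $[\pi/4,\pi)\cap\pi\mathbb{Q}$. As $H\to\infty$, the maximal principal curvature of each torus, divided by $H$, tends to its value $1+e^{2\max\omega}$ on the Wente torus. In the notation of the proof of Lemma~\ref{lem:metric}, $x=k/k'$ is fixed and $y-1/y=-(1+a)/A$ increases with $\alpha$. So $\max\omega$ is strictly increasing in $\Phi$, and the tori are noncongruent for large $H$.
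\end{proof}

\subsection{Tori of constant anisotropic mean curvature}

Let $\gamma$ be a smooth positive function on $\mathbb{S}^2$. A closed oriented surface in $\R^3$ with unit normal $\nu$ has \emph{constant anisotropic mean curvature} if it is a critical point of the sum of $\int\gamma(\nu)$ and a constant multiple of the signed volume.

\begin{theorem}
\label{thm:anisotropic}
There is $\epsilon>0$ such that for every smooth $\gamma$ with $\|\gamma-1\|_{C^5}<\epsilon$ there exists an immersed torus of constant anisotropic mean curvature in $\R^3$.
\end{theorem}
\begin{proof}
For $O\in\mathrm{SO}(3)$ let
\begin{equation*}
\Psi_O(x,\zeta)=|\zeta|\,\gamma\big(O\zeta/|\zeta|\big)+\tfrac13\,x\cdot\zeta.
\end{equation*}
For small $\epsilon$ all these integrands are close to $\Psi_0$. Choose $O$ to maximize $\cR(\Psi_O)$. Given $Y(x)=w+\Omega x$, put $\Psi^t=\Psi_{O\exp(t\Omega)}$ and $\Theta^t(x)=tw+\exp(t\Omega)x$. The signed volume is invariant under rigid motions, so the assumptions of Lemma~\ref{lem:criterion} hold with $\hat Y=Y$. Hence $X_{\Psi_O}$ is a critical point of $\cE_{\Psi_O}$, and the rotated torus $O\circ X_{\Psi_O}$ has constant anisotropic mean curvature for $\gamma$.
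\end{proof}

\end{document}
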